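\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper]{geometry}
\usepackage[breaklinks=true]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\len}{length}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\fP}{\mathfrak{P}}

\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{stand}[equation]{Assumption}
\newtheorem{remark}[equation]{Remark}

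\numberwithin{equation}{section}
\begin{document}

\title[Generators of modules over GWAs and almost commutative algebras]
{On generators of modules over generalized Weyl algebras and almost
commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16D25, 16S32, 16P40, 16W70, 19B10}
\keywords{Generalized Weyl algebra, almost commutative algebra, simple
noetherian ring, cyclic module, Forster--Swan theorem, stable rank}

\begin{abstract}
We prove that every finitely generated torsion module over a simple almost
commutative algebra in characteristic zero is cyclic. Hence every
one-sided ideal is generated by two elements, and Stafford's theorems on
stable rank, free summands and cancellation extend from the Weyl algebra
to every such domain. This covers differential operators on smooth affine
varieties, simple quotients of enveloping algebras, and simple
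quantizations of symplectic singularities. For the Weyl algebra, the
cyclicity statement was conjectured by Stafford in 1978. We prove the same
results for simple generalized Weyl algebras over an affine domain, with
an arbitrary automorphism. For almost commutative algebras that are not
simple, we obtain a Forster--Swan theorem with no dimension term.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and main results}\label{S1}

Generalized Weyl algebras (GWAs) were introduced by Bavula \cite{Ba1} as a
common framework for the first Weyl algebra, the enveloping algebra of
$\mathfrak{sl}_2$, and their many relatives; see \cite{Ga} for a survey. A
guiding question in the subject is how much of the module theory of these
two examples survives in general. For highest weight modules this was
worked out by Khare and Tikaradze \cite{KT}, who described the finite
blocks of Category $\calo$ over a triangular GWA, including all submodules
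of the indecomposable projective and tilting objects. Here we turn to
arbitrary finitely generated modules, which usually have infinite length.
We study the most basic invariant of such a module: the number of elements
needed to generate it.

The model is Stafford's work \cite{St2} on the Weyl algebra $A_n$ in
characteristic zero. He proved that every one-sided ideal of $A_n$ is
generated by two elements, that $A_n$ has stable rank two, and that
modules of rank at least two have free summands and satisfy cancellation.
None of these bounds depends on $n$. He also conjectured
\cite[Conjecture 3.8]{St2} that every finitely generated torsion
$A_n$-module is cyclic. For modules of finite length this is classical
\cite{ER}.

For a general simple noetherian ring, the known bounds grow with the Krull
dimension \cite{St1,St3}, and it is a long-standing problem whether two
generators suffice for every one-sided ideal (see the open problems in
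\cite{GW}). Stafford's argument uses the decomposition of $A_n$ as a
tensor product, and Bavula \cite{Ba2} extended it to tensor products of
suitable simple algebras of Krull dimension one. For differential
operators on a smooth affine variety, Coutinho and Holland \cite{CH}
obtained the bound of three generators. Bellamy's survey \cite{Be}
recounts this history and raises the corresponding questions for
quantized symplectic singularities.

We show that Stafford's theorems, together with the statement he
conjectured, hold for \emph{every} simple algebra in characteristic zero
whose associated graded algebra is commutative and finitely generated.
Nothing is assumed about the smoothness of the associated graded algebra
or about its Poisson bracket. They also hold for every simple GWA over an
affine domain. Finally, for almost commutative algebras that are not
simple, we determine the number of generators of a module to within one,
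in terms of its ranks at prime ideals, provided that the module has only
finitely many finite-dimensional simple quotients.

\subsection{The algebras}

Throughout, $\F$ is the ground field, modules are left modules unless
stated otherwise, and noetherian means noetherian on both sides.

\begin{defn}
Let $D$ be a commutative $\F$-algebra, $\theta$ an automorphism of $D$,
and $a \in D$. The \emph{GWA} $D(\theta,a)$ is generated over $D$ by $u$
and $d$, with relations
\[
ur = \theta(r)u, \qquad rd = d\theta(r), \qquad du = a, \qquad
ud = \theta(a) \qquad (r \in D).
\]
\end{defn}

The \emph{triangular GWA} $\calw(H,\theta,z_0,z_1)$ of \cite{KT} is
generated over a commutative algebra $H$ by $u$ and $d$, subject to the
first two relations above and to $ud = z_0 + d z_1 u$. Here $z_0 \in H$
and $z_1 \in H^\times$. It is a GWA over the polynomial ring $D = H[du]$
\cite[Section 2.1]{KT}.

\begin{defn}
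An $\F$-algebra $A$ is \emph{almost commutative} if it has an exhaustive
filtration $A_{\leq 0} \subset A_{\leq 1} \subset \cdots$ such that
$\gr A$ is a finitely generated commutative $\F$-algebra.
\end{defn}

We do not require $\gr A$ to be generated in degree one. By Lemma
\ref{Lrefilter} below, these are the algebras called \emph{somewhat
commutative} in \cite{MR}. They are noetherian. The class is closed under
quotients, and it contains the enveloping algebras of finite-dimensional
Lie algebras and the rings of differential operators on smooth affine
varieties in characteristic zero.

\subsection{Ranks at prime ideals}

A prime noetherian ring $B$ has a simple artinian ring of fractions
$Q(B)$, obtained by inverting the regular elements (non-zero-divisors). A
$B$-module is \emph{torsion} if each of its elements is killed by a
regular element.

\begin{defn}
Let $A$ be a noetherian ring, $P$ a prime ideal, and $M$ a finitely
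generated $A$-module. The \emph{rank of $M$ at $P$} is the rational number
\[
\rho_P(M) := \frac{\len \big( Q(A/P) \otimes_A M \big)}{\len Q(A/P)}.
\]
\end{defn}

Thus $\rho_P(M) = 0$ exactly when $M/PM$ is torsion over $A/P$. If $A$ is
a domain, then $\rho_0(M)$ is the usual rank. If $M$ is generated by $r$
elements, then $\rho_P(M) \leq r$ for every $P$.

\subsection{Main results}

\begin{utheorem}\label{Tsimple}
Let $A$ be a simple ring which is either
\begin{itemize}
\item[(i)] an almost commutative algebra over a field of characteristic
zero, or
\item[(ii)] a GWA $D(\theta,a)$, where $D$ is a finitely generated
commutative domain over an algebraically closed field.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item Every finitely generated torsion $A$-module $M$ is cyclic. More
precisely, for every regular $c \in A$ there exists $m \in M$ with
$M = Acm$. In particular, $A = Ac + Acf$ for some $f \in A$.

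\item Every finitely generated $A$-module $M$ is generated by
$\lceil \rho_0(M) \rceil + 1$ elements. In particular, every one-sided
ideal of $A$ is generated by two elements.

\item Suppose $A$ is a domain. Then $A$ has stable rank at most two. If
$M$ is finitely generated of rank at least two, then $M$ has a direct
summand isomorphic to $A$, and $M \oplus A \cong M' \oplus A$ implies
$M \cong M'$.
\end{enumerate}
\end{utheorem}

Part (3) implies that projective modules of rank at least two are
classified by their classes in $K_0(A)$. We record some algebras to which
case (i) applies.

\begin{cor}\label{Cexamples}
In characteristic zero, Theorem \ref{Tsimple} holds for:
\begin{enumerate}
\item the Weyl algebras, and the rings of (twisted) differential operators
on irreducible smooth affine varieties;
\item every simple quotient of $U(\mathfrak{g})$, for every
finite-dimensional Lie algebra $\mathfrak{g}$;
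\item every simple quotient of a filtered quantization of a conical
symplectic singularity, for instance of a spherical symplectic reflection
algebra;
\item every simple Ore extension $D[x;\delta]$ of a finitely generated
commutative algebra $D$ by a derivation.
\end{enumerate}
\end{cor}

Case (i) of Theorem \ref{Tsimple} is deduced from our next result, which
does not assume simplicity.

\begin{utheorem}\label{Tgen}
Let $A$ be an almost commutative algebra over a field of characteristic
zero. Let $M$ be a finitely generated $A$-module that has only finitely
many finite-dimensional simple quotients up to isomorphism. Suppose
$r \geq 1$ is an integer such that
\begin{itemize}
\item $\rho_P(M) \leq r$ for every prime ideal $P$ of finite codimension,
and
\item $\rho_P(M) < r$ for every prime ideal $P$ of infinite codimension.
\end{itemize}
Then $M$ is generated by $r$ elements. If $c \in A$ is regular modulo
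every prime ideal, the generators can be chosen in $cM$.
\end{utheorem}

Stafford's noncommutative Forster--Swan theorem \cite{St3} bounds the
number of generators of $M$ by the supremum over $P$ of
$\lceil \rho_P(M) \rceil + \operatorname{Kdim}(A/P)$. Theorem \ref{Tgen}
removes the Krull dimension. The strict inequality is needed, because $A_1$
has left ideals that are not principal. Some hypothesis on
finite-dimensional quotients is also needed, because line bundles on
affine varieties can require arbitrarily many generators.

For the triangular GWAs studied by Smith \cite{Sm}, which include
$U(\mathfrak{sl}_2)$, the conditions need only be tested on the central
characters and on the finite-dimensional simple objects of Category
$\calo$.

\begin{cor}\label{Csmith}
Let $\F$ be algebraically closed of characteristic zero, and let
$A = \calw(\F[h],\theta,z_0,1)$ with $\theta(h) = h-1$ and $z_0 \neq 0$.
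Choose $v \in \F[h]$ with $\theta(v) - v = z_0$, and let
$\Omega := du - v$, a central element. Let $M$ be a finitely generated
$A$-module such that:
\begin{enumerate}
\item $M/(\Omega - \gamma)M$ has rank less than $r$ over
$A/(\Omega - \gamma)$, for all $\gamma \in \F$;
\item $\dim \Hom_A(M,L) \leq r \dim L$ for every finite-dimensional simple
object $L$ of $\calo$, and $\Hom_A(M,L) = 0$ for all but finitely many
such $L$.
\end{enumerate}
Then $M$ is generated by $r$ elements.
\end{cor}

Many GWAs, among them the quantum examples in \cite{KT}, fall outside the
scope of Theorem \ref{Tgen}. They are treated by a separate argument,
which works in any characteristic.

\begin{utheorem}\label{Tgwa}
Let $D$ be a finitely generated commutative domain over an algebraically
closed field, and suppose $A = D(\theta,a)$ is simple. For every finitely
generated torsion $A$-module $M$ and every nonzero $c \in A$, there exists
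$m \in M$ with $M = Acm$.
\end{utheorem}

\begin{remark}\label{Rweyl}
The main idea is to differentiate a relation among generic elements with
respect to their coefficients. For the Weyl algebra this gives cyclicity
in a few lines. Give $A = A_n$ the Bernstein filtration, and give the
torsion module $M$ a good filtration, so that
$\dim M_{\leq N} = O(N^{2n-1})$. Let $\{ m_\beta \}$ be a basis of
$M_{\leq 2N}$, and put $m = \sum \tau_\beta m_\beta$ over the field
$K = \F(\tau)$. If $N$ is large, then
$\dim A_{\leq N} > \dim M_{\leq 3N}$, so $pm = 0$ for some nonzero
$p \in K \otimes A_{\leq N}$. Applying $\partial / \partial \tau_\beta$
shows that $p M_{\leq 2N} \subset (K \otimes A)m$. At most $N$ commutators
with the generators of $A$ turn $p$ into a nonzero scalar, as in Joseph's
proof of Bernstein's inequality. Hence
$M_{\leq N} \subset (K \otimes A)m$, and a general specialization of $m$
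generates $M$.

In general there is no such control on the ideal generated by $p$. We
therefore run the argument in the completion of the Rees algebra at each
point of $\Spec \gr A$, where infinitely many coefficients are available,
and then return to finite degree by counting conditions on jets. That last
step is in the spirit of Thom transversality and of Tougeron's properties
that hold ``in general'' \cite{To}. Generic operators play a related role
in Gromov's theorem on underdetermined systems \cite[Section 2.3.8]{Gr}
and in the work of Bernstein and Lunts \cite{BL}.
\end{remark}

The history given above is the literature as we know it. We claim no
priority for the special case of the Weyl algebra, should it have been
settled in the meantime. The problem for arbitrary simple noetherian rings
is not resolved here.

\subsection*{Organization of the paper}
Section \ref{Sprelim} collects the facts that we need about ranks and
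about completions of Rees algebras. In Section \ref{Slocal} we show that
generic jets generate a completed module. Section \ref{Sglobal} deduces
Theorem \ref{Tgen} and Corollary \ref{Csmith}. Section \ref{Sgwa}, which
is independent of the previous three, proves Theorem \ref{Tgwa}. Theorem
\ref{Tsimple} is proved in Section \ref{Sstable}.

\section{Ranks, Rees algebras and completions}\label{Sprelim}

We use Goldie's theorem and its standard consequences \cite{GW,MR} without
comment. In particular, finitely many elements of a torsion module over a
prime noetherian ring are killed by a single regular element.

\subsection{Ranks over artinian rings}

The first lemma transfers the hypotheses of Theorem \ref{Tgen} from $A$ to
any simple artinian ring that receives a map from $A$. The proof is a
familiar bimodule argument; compare \cite[Chapter 8]{GW}.

\begin{lemma}\label{Lrank}
Let $A$ be noetherian, $Q$ simple artinian, and $\psi : A \to Q$ a ring
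homomorphism. Let $V_1, \dots, V_k$ be the composition factors of $Q$ as a
$Q$-$A$-bimodule, and let $P_i$ be the annihilator of $V_i$ in $A$. Then:
\begin{enumerate}
\item Each $P_i$ is prime, and for every finitely generated $A$-module
$M$,
\[
\frac{\len(Q \otimes_A M)}{\len Q} \leq \max_i \rho_{P_i}(M).
\]
\item If $\psi(b)$ is a unit, then $b \notin P_i$ for all $i$. If $c$ is
regular modulo every $P_i$, then $\psi(c)$ is a unit.
\item If $Q$ is finite-dimensional over a central subfield, then each
$A/P_i$ satisfies a polynomial identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $V = V_i$ and $P = P_i$. For an ideal $I$ of $A$, the sub-bimodule
$VI$ is $0$ or $V$; hence $P$ is prime. The torsion elements of the right
$A/P$-module $V$ form a sub-bimodule. If it were all of $V$, one regular
element of $A/P$ would kill a finite set of left generators, hence all of
$V$, which is absurd. So regular elements of $A/P$ act injectively on $V$.
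They act bijectively because $V$ has finite length on the left.

Thus $V$ is a right $Q(A/P)$-module, and
$V \otimes_A M = V \otimes_{Q(A/P)} (Q(A/P) \otimes_A M)$ has length
$\rho_P(M) \len V$ over $Q$. Part (1) follows by right exactness of the
tensor product. For (2), right multiplication by an element of $A$ is
bijective on $Q$ if and only if it is bijective on every $V_i$. For (3),
$A/P$ acts faithfully on the finite-dimensional vector space $V$.
\end{proof}

\begin{lemma}\label{Lpi}
Let $A$ be a finitely generated noetherian $\F$-algebra, and let $M$ be a
finitely generated module with only finitely many finite-dimensional
simple quotients up to isomorphism. If $P$ is prime, $A/P$ satisfies a
polynomial identity, and $\rho_P(M) > 0$, then $P$ is the annihilator of
one of these quotients.
\end{lemma}

\begin{proof}
By the Nullstellensatz for affine PI algebras \cite[Section 13.10]{MR},
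the maximal ideals of $A/P$ have finite codimension and intersect in zero.
Since $\rho_P(M) > 0$, there is a nonzero homomorphism
$\varphi : M \to A/P$. A maximal ideal that does not contain $\varphi(M)$
is the annihilator of a finite-dimensional simple quotient of $M$. So
there are finitely many such ideals, and their product kills $\varphi(M)$.
As $A/P$ is prime, one of them is zero.
\end{proof}

\subsection{Rees algebras}

\begin{lemma}\label{Lrefilter}
An almost commutative algebra $A$ has a filtration for which $\gr A$ is
commutative and generated over $\F$ by finitely many elements of positive
degree.
\end{lemma}

\begin{proof}
Lift homogeneous generators of the given $\gr A$, of degrees
$\delta_i \geq 0$, to elements $z_i \in A$. Write each $[z_i,z_j]$ as a
linear combination of monomials of degree less than $\delta_i + \delta_j$,
and let $\ell$ bound the lengths of the monomials that occur. Give $z_i$
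the new degree $\ell \delta_i + 1$. Those monomials then have new degree
at most $\ell(\delta_i + \delta_j)$, which is less than that of $z_i z_j$.
The filtration by new degree is as required.
\end{proof}

\begin{stand}\label{Stand}
Until the end of Section \ref{Sglobal}, we fix $A, M, r, c$ as in Theorem
\ref{Tgen}, a filtration of $A$ as in Lemma \ref{Lrefilter}, and a good
filtration $M_{\leq 0} \subset M_{\leq 1} \subset \cdots$ of $M$.
\end{stand}

Put $R := \gr A$, and form the Rees algebra and module
\[
\bA := \bigoplus_{i \geq 0} A_{\leq i} t^i, \qquad
\bM := \bigoplus_{i \geq 0} \bM_i, \quad \bM_i := M_{\leq i} t^i.
\]
Then $\bA/t\bA = R$. The algebra $\bA$ is generated by the central element
$t$ and by homogeneous elements $z_1, \dots, z_l$ of positive degree. We
write $\tilde c \in \bA$ for the product of $c$ with a fixed, sufficiently
large power of $t$.

Let $\Lambda$ be a commutative $\F$-algebra and $x : R \to \Lambda$ a
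homomorphism. We also regard $x$ as a homomorphism $\bA \to \Lambda$ that
kills $t$. Give $z_i - x(z_i)$ weight $1$ and $t$ weight $3$. Let
$G^j \subset \Lambda \otimes \bA$ be the ideal spanned by the products of
these elements of weight at least $j$. Since
$[z_i,z_j] \in t\bA \subset G^3$, the associated graded ring of the
filtration $G$ is a quotient of a polynomial ring over $\Lambda$ in
finitely many variables. Define
\[
\hA_x := \varprojlim_j\, (\Lambda \otimes \bA)/G^j, \qquad
\hM_x := \varprojlim_j\, (\Lambda \otimes \bM)/G^j \bM.
\]

\begin{remark}\label{Rstandard}
Suppose $\Lambda = K$ is a field. We use the following standard facts.
\begin{enumerate}
\item The ring $\hA_x$ is complete with noetherian associated graded ring.
Hence it is noetherian, $\hM_x$ is generated over it by the image of
$\bM$, and all submodules of $\hA_x$ and of $\hM_x$ are closed
\cite[Chapter II]{LO}. Moreover, $\hA_x$ is local with residue field $K$,
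it is a $K[[t]]$-algebra, and $\hA_x / t\hA_x$ is commutative.

\item The ideal $G^1$ is generated by the centralizing sequence
$t, z_1 - x(z_1), \dots, z_l - x(z_l)$, so it has the Artin--Rees property
\cite[Section 4.2]{MR}. Its powers are cofinal with the $G^j$.

\item The inclusion $A \subset A[t^{\pm 1}] = \bA[t^{-1}]$ gives a
homomorphism $A \to \hA_x[t^{-1}]$, and $\hM_x[t^{-1}]$ is a quotient of
$\hA_x[t^{-1}] \otimes_A M$.
\end{enumerate}
\end{remark}

When $\Lambda$ is a field, we say that $g_1, \dots, g_r \in \hM_x$
\emph{generate up to $t$} if they generate $\hM_x[t^{-1}]$ over
$\hA_x[t^{-1}]$. This property spreads out from the generic point of any
family. The base of the family need not be noetherian, which will be
important.

\begin{lemma}\label{Lspread}
Let $\Lambda$ be a domain, and let $g_1, \dots, g_r \in \hM_x$. Suppose
their images over the fraction field of $\Lambda$ generate up to $t$. Then
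there is a nonzero $\gamma \in \Lambda$ such that their images generate up
to $t$ for every homomorphism from $\Lambda[\gamma^{-1}]$ to a field.
\end{lemma}

\begin{proof}
Let $C_j$ be the quotient of $(\Lambda \otimes \bM)/G^j\bM$ by the
submodule generated by the $g_i$. Its formation commutes with base change.
Over a field, submodules of $\hM_x$ are closed, so the $g_i$ generate up
to $t$ if and only if a single power of $t$ kills all $C_j$.

The sum $\bigoplus_j \ker(C_{j+1} \to C_j)$ is a quotient of the
associated graded module of $\Lambda \otimes \bM$. So it is finitely
generated over a polynomial ring over $\Lambda$. By generic freeness it
becomes free over $\Lambda[\gamma^{-1}]$ for some $\gamma \neq 0$. (This
holds over any domain. By Dickson's lemma, finitely many relations account
for all leading monomials of relations; let $\gamma$ be the product of
their leading coefficients.) Hence every $C_j[\gamma^{-1}]$ is
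torsion-free over $\Lambda$. A power of $t$ that kills all $C_j$ over the
fraction field therefore kills all $C_j[\gamma^{-1}]$, and so kills all of
their specializations.
\end{proof}

\begin{lemma}\label{Lartin}
Suppose $\Lambda = K$ is a field. Every simple artinian quotient ring $B$
of $\hA_x[t^{-1}]$ is finite-dimensional over $K(\!(t)\!)$.
\end{lemma}

\begin{proof}
Let $C$ be the image of $\hA_x$ in $B$. Then $t$ is regular in $C$, and
$\bar C := C/tC$ is a commutative noetherian local ring. It suffices to
show that $\bar C$ has finite length, since $C$ is then finitely generated
over $K[[t]]$.

Choose $b$ in the maximal ideal of $C$ whose image avoids the non-maximal
associated primes of $\bar C$. Right multiplication by $b$ is an
endomorphism of the finite length module $B$, so it has finitely many
eigenvalues in $K(\!(t)\!)$. After adding an element of $Kt$ to $b$, we
may therefore assume that $b$ is a unit of $B$. Then $t$ acts nilpotently
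on $C/Cb$. The snake lemma gives
\[
\ker(t \mid C/Cb) \cong \ker(b \mid \bar C), \qquad
\operatorname{coker}(t \mid C/Cb) \cong
\operatorname{coker}(b \mid \bar C).
\]
The kernel has finite length by the choice of $b$. Hence $C/Cb$ has finite
length, and the kernel and cokernel have equal length. The same equality
holds for multiplication by $b$ on the largest finite length ideal
$\Gamma$ of $\bar C$, and so also on $\bar C/\Gamma$. But $b$ is injective
on $\bar C/\Gamma$. Thus it is surjective there, and $\bar C = \Gamma$ by
Nakayama's lemma.
\end{proof}

\section{Generic jets and local generation}\label{Slocal}

Throughout this section, $f$ is one of the generators $z_i$ of $\bA$, and
$s > 0$ is its degree. We complete at points $x$ of
$X_f := \Spec R/(f-1)$. At such a point $f - 1 \in G^1$. Hence $f$ is a
unit of $\hA_x$, and so is
\[
f^q := \sum_{i \geq 0} \binom{q}{i} (f-1)^i, \qquad q \in \Lambda.
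\]

\subsection{Jets of homogeneous elements}

The associated graded objects of $\bA$ and $\bM$ for the $t$-adic
filtration are $R[t]$ and $(\gr M)[t]$. Their parts of total degree
divisible by $s$ form a finitely generated algebra and a finitely
generated module over it. Choose bihomogeneous generators for these, the
first algebra generator being $t^s$. Lift them to homogeneous elements
\[
a_1 = t^s,\ a_2, \dots, a_k \in \bA, \qquad e_1, \dots, e_h \in \bM,
\]
and write $\deg a_i = s n_i$, with $n_i > 0$. Put
\[
y_i := a_i - x(a_i) f^{n_i} \in G^1.
\]
Note that $y_i = a_i$ whenever $a_i \in t\bA$; in particular, $y_1 = t^s$.
For an index $\alpha = (\alpha_1, \dots, \alpha_k; \kappa)$, let
$s\, n(\alpha)$ be the degree of
$y_1^{\alpha_1} \cdots y_k^{\alpha_k} e_\kappa$, and define
\begin{equation}\label{Ev}
v_\alpha := f^{-n(\alpha)}\, y_1^{\alpha_1} \cdots y_k^{\alpha_k}
e_\kappa \in \hM_x.
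\end{equation}
These elements tend to zero in $\hM_x$.

\begin{lemma}\label{Ljets}
Suppose $\Lambda = K$ is a field.
\begin{enumerate}
\item The elements
$f^{j - n(\alpha)} y_1^{\alpha_1} \cdots y_k^{\alpha_k} e_\kappa$ with
$n(\alpha) \leq j$ span $K \otimes \bM_{sj}$.
\item Let $E := \hA_x[t^{-1}]$, and let $\varphi : \hM_x[t^{-1}] \to S$ be
a surjection of $E$-modules. If $b \in E$ kills $\varphi(v_\alpha)$ for
all but finitely many $\alpha$, then $bS = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The corresponding assertion holds in the module $K \otimes (\gr M)[t]$
over the commutative ring $K \otimes R[t]$. The $t$-adic filtration of
$\bM_{sj}$ is finite, so the assertion lifts.

(2) Let $U$ be the $K$-span of all $v_\alpha$. For $e \in \Z$, let $J_e$
be the left ideal of elements of $E$ that kill $f^{-e}\varphi(U)$. Then
$J_{e+1} = J_e f$. Multiplication by $t^s f^{-1}$ sends $v_\alpha$ to
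$v_{\alpha'}$, where $\alpha'$ is obtained by increasing $\alpha_1$ by
one. Since $t$ is a central unit, this has two consequences: $b \in J_e$
for large $e$, and $J_e \subset J_{e+1}$ for all $e$.

The ring $E$ is noetherian, so $J_e = J_{e+1}$ for some $e$. Multiplying
on the right by powers of $f$ shows that all $J_e$ are equal. By (1),
$f^j U$ contains the image of $K \otimes \bM_{sj}$. Hence $b$ kills
$\varphi(K \otimes \bM_{sj})$ for all $j$, and so it kills
$\varphi(K \otimes \bM)$. We may assume $b \in \hA_x$. The elements of
$\hM_x$ killed by $\varphi$ form a closed submodule, and the image of
$K \otimes \bM$ is dense. Therefore $bS = 0$.
\end{proof}

\subsection{Differentiating a relation}

Introduce variables $q$ and $\xi_{i\alpha}$, where $1 \leq i \leq r$ and
$\alpha$ is as in \eqref{Ev}. Define the infinite-dimensional affine scheme
\[
\mathcal{J} := \Spec\, (R/(f-1))[q][\xi_{i\alpha}].
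\]
A point $(x,q,\xi)$ of $\mathcal{J}$ with values in $\Lambda$ determines
elements
\begin{equation}\label{Eg}
g_i := \tilde c\, f^q \sum_\alpha \xi_{i\alpha} v_\alpha \in \hM_x,
\qquad 1 \leq i \leq r.
\end{equation}
We call a point with values in a field \emph{good} if $g_1, \dots, g_r$
generate up to $t$. The next result is the heart of the proof of Theorem
\ref{Tgen}. It says that a point is good as soon as all but finitely many
of its coordinates are generic.

\begin{prop}\label{Plocal}
Let $I$ be a finite set of pairs $(i,\alpha)$, and let $(x,q,\xi)$ be a
point of $\mathcal{J}$ with values in a field $K$. Suppose that $x$, $q$
and the coordinates $\xi_{i\alpha}$ with $(i,\alpha) \in I$ are defined
over a subfield $K_0$. Suppose also that the other $\xi_{i\alpha}$ are
algebraically independent over $K_0$ and generate $K$ over it. Then the
point is good.
\end{prop}

\begin{proof}
Put $E := \hA_x[t^{-1}]$ and $M' := \hM_x[t^{-1}]$. If the point is not
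good, there is a surjection $\varphi : M' \to S$ onto a simple $E$-module
with $\varphi(g_i) = 0$ for all $i$. Let $\fP$ be the annihilator of $S$,
and let $B := E/\fP$, a prime noetherian ring.\medskip

\noindent \textbf{Step 1:} \textit{The element $\tilde c$ is regular in
$B$, the $B$-module $M'/\fP M'$ has rank less than $r$, and $S$ is a
torsion $B$-module.}

Apply Lemma \ref{Lrank} to $A \to Q(B)$, obtaining primes $P_i$ of $A$.
Part (2) of that lemma gives the first assertion. Next, write
$f = f_0 t^s$ with $f_0 \in A$. For every monic polynomial $p$ over $\F$,
of degree $n$, we have $t^{sn} p(f_0) \equiv f^n$ modulo $t\bA$. So
$p(f_0)$ is a unit of $E$, and it lies in no $P_i$. Thus every $P_i$ has
infinite codimension. Since $M'/\fP M'$ is a quotient of $B \otimes_A M$,
the second assertion follows from Lemma \ref{Lrank}(1).

If $S$ is not torsion, then it embeds in $B$. Then $B$ has a minimal left
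ideal, so it is simple artinian. By Lemmas \ref{Lartin} and
\ref{Lrank}(3), each $A/P_i$ satisfies a polynomial identity. As $P_i$ has
infinite codimension, Lemma \ref{Lpi} gives $\rho_{P_i}(M) = 0$. Hence
$B \otimes_A M = 0$, which is impossible because this module maps onto
$S$.\medskip

\noindent \textbf{Step 2:} \textit{Differentiation.}

By Step 1, the map $B^r \to M'/\fP M'$ given by the $g_i$ is not
injective. After renumbering, we obtain a relation
\begin{equation}\label{Erelation}
\sum_{i=1}^r p_i g_i = \sum_\nu \pi_\nu w_\nu, \qquad
p_i \in E, \quad p_1 \notin \fP, \quad \pi_\nu \in \fP, \quad
w_\nu \in M',
\end{equation}
with finitely many $\nu$.

For $(1,\alpha) \notin I$, let $\partial_\alpha$ be the $K_0$-linear
derivation $\partial / \partial \xi_{1\alpha}$ of $K$. It acts on
$K \otimes \bA$ and $K \otimes \bM$ through the first factor. It preserves
the filtration $G$ because $x$ is defined over $K_0$, so it extends to $E$
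and $M'$. It kills $\tilde c$, $f^q$ and every $v_\beta$. Thus
$\partial_\alpha g_1 = \tilde c f^q v_\alpha$, and
$\partial_\alpha g_i = 0$ for $i > 1$. Apply
$\varphi \circ \partial_\alpha$ to \eqref{Erelation}. Since
$\varphi(g_i) = 0$ and $\fP S = 0$, we get
\begin{equation}\label{Ediff}
p_1 \tilde c f^q\, \varphi(v_\alpha) =
\sum_\nu \partial_\alpha(\pi_\nu)\, \varphi(w_\nu)
\qquad \text{whenever } (1,\alpha) \notin I.
\end{equation}

\noindent \textbf{Step 3:} \textit{A single regular element of $B$ kills
the right-hand side of \eqref{Ediff} for all $\alpha$.}

The right-hand side need not vanish, because $\fP$ may depend on $\xi$.
However, by the Leibniz rule,
\[
\Delta : \fP \longrightarrow \prod_\alpha B, \qquad
\pi \longmapsto (\partial_\alpha(\pi) + \fP)_\alpha
\]
is a homomorphism of $E$-bimodules. Its image $T$ is a $B$-bimodule that
is finitely generated on the left. Since $S$ is torsion, some regular
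$b \in B$ kills all $\varphi(w_\nu)$. Right multiplication by $b$ is an
injective endomorphism of the left module $T$. So $T$ and $Tb$ have the
same rank, and $T/Tb$ is a torsion left module. Choose a regular
$b' \in B$ with $b' \Delta(\pi_\nu) \in Tb$ for all $\nu$. Then
$b' \partial_\alpha(\pi_\nu) \in Bb$ for all $\alpha$ and $\nu$, so $b'$
has the required property.\medskip

It follows that $b' p_1 \tilde c f^q$ kills all but finitely many
$\varphi(v_\alpha)$. By Lemma \ref{Ljets}(2), it is zero in $B$. But $b'$,
$\tilde c$ and $f^q$ are regular in $B$, so $p_1 \in \fP$. This
contradicts \eqref{Erelation}.
\end{proof}

\section{From jets to generators}\label{Sglobal}

We first show that only finitely many coordinates need to be in general
position. For a finite set $I$ of pairs $(i,\alpha)$, let
$\mathcal{J}_I := X_f \times \mathbb{A}^1 \times \mathbb{A}^I$, and let
$\mathcal{J} \to \mathcal{J}_I$ be the projection.

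\begin{prop}\label{Pfinite}
There exist a finite set $I$ and a closed subset
$Z \subset \mathcal{J}_I$ with $\dim Z < |I|$, such that every point of
$\mathcal{J}$ that does not lie over $Z$ is good.
\end{prop}

\begin{proof}
Call $(I,Z)$ \emph{sufficient} if every point that does not lie over $Z$
is good. The pair $(\emptyset, \mathcal{J}_\emptyset)$ is sufficient. So
it is enough to show that if $(I,Z)$ is sufficient and $Z$ is nonempty,
then $\dim Z - |I|$ can be lowered.

Let $Y$ be an irreducible component of $Z$, with its reduced structure.
Its preimage in $\mathcal{J}$ is the spectrum of the domain
$\F[Y][\xi_{i\alpha} : (i,\alpha) \notin I]$. The generic point is good by
Proposition \ref{Plocal}. By Lemma \ref{Lspread}, there is a nonzero
function $\gamma_Y$ on this preimage such that all points with
$\gamma_Y \neq 0$ are good. Choose a finite set $I' \supset I$ that
contains the indices of all variables occurring in the $\gamma_Y$. Let
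$Z'$ be the union of the zero loci of the $\gamma_Y$ in
$Y \times \mathbb{A}^{I' \setminus I}$. Then $(I',Z')$ is sufficient, and
$\dim Z' - |I'| < \dim Z - |I|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgen}]
Apply Proposition \ref{Pfinite} to each of $f = z_1, \dots, z_l$. Choose a
common multiple $N$ of their degrees, so large that:
\begin{enumerate}
\item[(a)] for each $f$, every pair $(i,\alpha)$ in the corresponding set
$I$ has $n(\alpha) \leq N / \deg f$;
\item[(b)] $M_{\leq N}$ maps onto $M/PM$ whenever $P$ is the annihilator
of a finite-dimensional simple quotient of $M$.
\end{enumerate}
Let $\{ \mu_\beta \}$ be a basis of $M_{\leq N}$, let
$K := \F(\tau_{i\beta})$ be a field of rational functions, and put
\[
m_i := \sum_\beta \tau_{i\beta} \mu_\beta \quad (1 \leq i \leq r), \qquad
C := (K \otimes M) \Big/ \sum_i (K \otimes A)\, c m_i.
\]
We claim that $C = 0$. Granting this, the generators of $M$ are
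combinations of the $cm_i$ with coefficients in $K \otimes A$. These
identities involve finitely many denominators. As $\F$ is infinite, we can
specialize the $\tau_{i\beta}$ to elements of $\F$, and the theorem
follows.\medskip

\noindent \textbf{Step 1:} \textit{$C$ is finite-dimensional over $K$.}

Let $\bC$ be the Rees module of $C$ for the filtration induced from $M$.
It is a quotient of $K \otimes \bM$ on which $t$ is injective, and in
which the elements $\tilde c\, m_i t^N$ vanish. Suppose that $C$ is
infinite-dimensional. Then the support of $\gr C = \bC / t\bC$ is a cone
of positive dimension. So for one of the generators $f$, it contains a
point $x$ of $X_f$ with values in the algebraic closure $\overline{K}$.

Let $I$ and $Z$ be the data attached to $f$. Put $j := N/\deg f$ and
$I' := \{ (i,\alpha) : n(\alpha) \leq j \}$, a finite set that contains
$I$ by (a). By Lemma \ref{Ljets}(1), the linear map
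\[
\F(x)^{I'} \longrightarrow \F(x) \otimes \bM_N^{\oplus r}, \qquad
\xi \longmapsto \Big( \sum_\alpha \xi_{i\alpha}\, f^{j - n(\alpha)}
y_1^{\alpha_1} \cdots y_k^{\alpha_k} e_\kappa \Big)_i
\]
is surjective. Choose a section of this map and a basis of its kernel,
both over $\F(x)$. Let $\xi$ be the image of $(m_i t^N)_i$ under the
section, plus a combination of the basis vectors of the kernel with new
indeterminates $\eta$ as coefficients. The field
$\F(x,\xi) = \F(x,\tau,\eta)$ has transcendence degree at least $|I'|$
over $\F$, because $|I'|$ is the total number of variables $\tau$ and
$\eta$.

Set $\xi_{i\alpha} := 0$ outside $I'$. Then $(x,j,\xi)$ is a point of
$\mathcal{J}$ with values in $K' := \overline{K}(\eta)$, and its elements
\eqref{Eg} are $g_i = \tilde c\, m_i t^N$. The coordinates of its image in
$\mathcal{J}_I$ generate a field of transcendence degree at least $|I|$.
Since $\dim Z < |I|$, this image is not in $Z$, and the point is good.

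Write $\bC' := K' \otimes_K \bC$. Goodness implies that for some $e$, the
submodule $t^e \bC'$ lies in $G^i \bC'$ for every $i$. By the Artin--Rees
property, $t^e \bC' = G^1 t^e \bC'$. Since $t$ is injective on $\bC'$, it
follows that $\bC' = G^1 \bC'$. This says that $x$ is not in the support
of $\gr C$, a contradiction.\medskip

\noindent \textbf{Step 2:} \textit{$C = 0$.}

Otherwise $C$ has a finite-dimensional simple quotient $S$. Let $Q$ be the
quotient of $K \otimes A$ by the annihilator of $S$, and let $P$ be the
kernel of $A \to Q$. The $Q$-$A$-bimodule $Q$ is simple, and
$Q \otimes_A M \neq 0$. By Lemmas \ref{Lrank} and \ref{Lpi}, $P$ is one of
the ideals in (b).

The module $M/PM$ over the simple finite-dimensional algebra $A/P$ has
rank at most $r$. So its generating $r$-tuples form a nonempty Zariski
open subset of $(M/PM)^r$. Moreover, $c$ is a unit of $A/P$. By (b), the
generic elements $cm_i$ therefore generate $K \otimes M/PM$. But this
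module maps onto $S$, and the $cm_i$ map to zero. This contradiction
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Csmith}]
Giving $h$ degree one and $u,d$ large degrees shows that $A$ is almost
commutative. It is the GWA over $\F[h,\Omega]$ with $a = \Omega + v$. We
recall its prime ideals (compare \cite{Sm}).

The algebra $\F(\Omega) \otimes_{\F[\Omega]} A$ is simple, by the
criterion stated at the start of Section \ref{Sgwa}. So every nonzero
prime of $A$ contains some $\Omega - \gamma$. A nonzero ideal of the
domain $A/(\Omega - \gamma)$ is graded by the eigenvalues of
$\operatorname{ad} h$, hence contains a nonzero polynomial in $h$. The
quotient by such an ideal has finitely many graded pieces, each of finite
dimension. Thus the primes of $A$ are $0$, the ideals $(\Omega - \gamma)$,
and the annihilators of the finite-dimensional simple modules $L$, all of
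which lie in $\calo$.

The rank of $M$ at the annihilator of $L$ is $\dim \Hom_A(M,L) / \dim L$.
The prime $(\Omega - \gamma)$ is generated by a central element, so it is
localizable \cite[Section 4.2]{MR}. Nakayama's lemma over the localization
gives $\rho_0(M) \leq \rho_{(\Omega - \gamma)}(M) < r$. Now apply Theorem
\ref{Tgen}.
\end{proof}

\section{Torsion modules over simple generalized Weyl algebras}\label{Sgwa}

In this section $\F$ is algebraically closed, $D$ is a finitely generated
commutative domain over $\F$, and $A = D(\theta,a)$ is simple. By
\cite{Jo,Ba3}, a GWA over a commutative noetherian domain is simple if and
only if:
\begin{itemize}
\item $\theta$ has infinite order, and $D$ has no $\theta$-stable ideals
other than $0$ and $D$;
\item $Da + D\theta^i(a) = D$ for all $i \geq 1$.
\end{itemize}
For a triangular GWA, the second condition says that all the sets
$[\lambda]$ that index blocks of Category $\calo$ in \cite{KT} are
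singletons.

Let $X$ be the variety of $\F$-points of $D$. For $y \in X$ and
$j \in \Z$, define $y_j \in X$ by $r(y_j) = \theta^j(r)(y)$ for $r \in D$.
By the criterion, $\dim X \geq 1$, and no nonempty proper closed subset of
$X$ is periodic. In particular, the points $y_j$ are distinct. Moreover,
$a(y_j) = 0$ for at most one $j$.

\subsection{Returns of an orbit to a subvariety}

We need a version, uniform in the starting point, of the weak dynamical
Mordell--Lang theorem of Bell, Ghioca and Tucker \cite{BGT}.

\begin{lemma}\label{Ldensity}
Let $Y \subsetneq X$ be closed. The number of $j$ with $y_j \in Y$, in an
interval of $N$ consecutive integers, is $o(N)$ as $N \to \infty$,
uniformly in the interval and in $y \in X$.
\end{lemma}

\begin{proof}
Put $\delta(Y) := \limsup_N \sup_y N^{-1} \# \{ 0 \leq j < N :
y_j \in Y \}$. Suppose $Y$ is minimal among proper closed subsets with
$\delta(Y) > 0$. Since $\delta$ is subadditive, $Y$ is irreducible. It is
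not periodic, so its translates $Y_i := \{ y : y_i \in Y \}$ are distinct.
By minimality and translation invariance, $\delta(Y_i \cap Y_{i'}) = 0$
for $i \neq i'$.

Fix $n$. An orbit segment of length $N$ meets $Y_0, \dots, Y_{n-1}$
equally often, up to an error of $n$. It meets their pairwise
intersections $o(N)$ times. Hence $n \delta(Y) \leq 1$. This holds for
every $n$, which is a contradiction.
\end{proof}

\subsection{Generic elements along an orbit}

The ring $A$ is a $\Z$-graded noetherian domain \cite{Ba1}, with
$A = \bigoplus_j D w_j$. Here $w_j := u^j$ for $j \geq 0$ and
$w_j := d^{-j}$ for $j < 0$. We have
\begin{equation}\label{Ewalk}
w_j r = \theta^j(r) w_j, \qquad w_j w_i = \sigma_{j,i}\, w_{j+i},
\end{equation}
where $\sigma_{j,i} \in D$ is described as follows. Label the edge between
$\nu - 1$ and $\nu$ in $\Z$ by $\theta^\nu(a)$. Then $\sigma_{j,i}$ is the
product of the labels of the edges crossed twice by the walk
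$0 \to j \to j+i$. All of these edges lie between $j$ and $j+i$.

\begin{proof}[Proof of Theorem \ref{Tgwa}]
Let $e_1, \dots, e_h$ generate $M$, and choose a nonzero $b \in A$ that
kills all of them. Multiplying $b$ on the left and $c$ on the right by
suitable $w_j$, we may assume that
\[
b = \sum_{i=0}^{\ell} b_i w_i, \qquad c = \sum_{i=0}^{\ell'} c_i w_i,
\qquad b_i, c_i \in D, \quad b_0 b_\ell c_0 \neq 0.
\]
For a finite interval $I \subset \Z$, let
$M_I := \sum_{p \in I} \sum_\kappa D w_p e_\kappa$. Put
\[
g := c_0\, b_0\, \theta^{-\ell}(b_\ell)
\prod_{\nu = 0}^{\ell - 1} \theta^{-\nu}(a) \neq 0.
\]
In Steps 1--3 we fix $y \in X$, and call an integer $p$ \emph{bad} if
$g(y_p) = 0$. The integers $N$ and $N'$ chosen below do not depend on
$y$.\medskip

\noindent \textbf{Step 1:} \textit{Local generators.}

Call $(p,\kappa)$ a \emph{target} if $p$ is bad or $0 \leq p < \ell$.
Suppose $p$ is not bad. By \eqref{Ewalk}, the coefficient of
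$w_p e_\kappa$ is nonzero at $y$ in each of the relations
$w_p b e_\kappa = 0$ and $w_{p - \ell} b e_\kappa = 0$. So after
localizing $D$ at $y$, the element $w_p e_\kappa$ lies in both
$M_{[p+1, p+\ell]}$ and $M_{[p-\ell, p-1]}$. Now let
$I \supset [0,\ell]$. Working outwards from $[0,\ell-1]$, we see that the
fibre of $M_I$ at $y$ is spanned by the elements $w_p e_\kappa$ for which
$(p,\kappa)$ is a target and $p \in I$.\medskip

\noindent \textbf{Step 2:} \textit{Assigning indices to targets.}

Let $N \geq \ell + \ell'$ be large. Call $j$ \emph{usable} for $p$ if $j$
is not bad, $j$ is divisible by $\ell' + 1$, $|j - p| \leq N$, and
$\sigma_{j,p-j}(y) \neq 0$. At most one edge has a label that vanishes at
$y$. So the last condition holds for all $j \in [p-N,p]$ or for all
$j \in [p,p+N]$. By Lemma \ref{Ldensity}, at least $N/(\ell'+1) - o(N)$
integers are usable for $p$, while only $o(N)$ targets lie within distance
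$2N$ of $p$. Thus if $N$ is large enough, we can assign greedily to each
target a set of $\dim X + 1$ usable integers, so that these sets are
pairwise disjoint. We fix such an $N$.

By Lemma \ref{Ldensity} again, there exist $N'$ and an interval $I$ with
$[-3N,3N] \subset I \subset [-N',N']$, such that no bad integer lies
within distance $3N$ of an endpoint of $I$. Every $j$ assigned to a target
in $I$ then satisfies
\begin{equation}\label{Ewindow}
[j - N,\ j + N + \ell'] \subset I.
\end{equation}

\noindent \textbf{Step 3:} \textit{A codimension estimate.}

Let $V \subset D$ be the span of the monomials of degree at most $2N'$ in
a set of algebra generators. Elements of $V$ take arbitrary values at any
$2N'+1$ distinct points of $X$. Let $\mathcal{V}$ be the affine space of
tuples $(r_{i\kappa})$ of elements of $V$, with $|i| \leq N$ and
$1 \leq \kappa \leq h$. To such a tuple attach
\[
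m := \sum_{i,\kappa} r_{i\kappa} w_i e_\kappa.
\]
If $j$ satisfies \eqref{Ewindow}, then $w_j c m \in M_I$. Its image in the
fibre at $y$ is a linear function of the values $r_{i\kappa}(y_{j'})$ with
$j \leq j' \leq j + \ell'$. The coefficient of $r_{i\kappa}(y_j)$ is
\begin{equation}\label{Ecoeff}
c_0(y_j)\, \sigma_{j,i}(y)\, w_{j+i} e_\kappa.
\end{equation}
The values $r_{i\kappa}(y_{j'})$ with $j' \in I$ are independent linear
coordinates on $\mathcal{V}$.

By Step 1, some set of targets in $I$ gives a basis of the fibre of $M_I$.
For $1 \leq k \leq \dim X + 1$, take the $k$th integer $j$ assigned to
each of these targets, and let $\Delta_k$ be the determinant of the
corresponding vectors $w_j c m$ in this basis. By \eqref{Ecoeff}, the
product of the coordinates $r_{p-j,\kappa}(y_j)$ occurs in $\Delta_k$ with
nonzero coefficient. The assigned integers are distinct multiples of
$\ell'+1$, so different $\Delta_k$ involve disjoint sets of coordinates.
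Hence their common zero locus has codimension greater than $\dim X$ in
$\mathcal{V}$. Outside this locus, the elements $w_j c m$ with $j$
satisfying \eqref{Ewindow} span the fibre of $M_I$ at $y$.\medskip

\noindent \textbf{Step 4:} \textit{Conclusion.}

For each interval $I$ with $0 \in I \subset [-N',N']$, consider the set of
points of $\mathcal{V} \times X$ at which the elements $w_j c m$ with $j$
satisfying \eqref{Ewindow} fail to span the fibre of $M_I$. This set is
the support of a coherent sheaf, so it is closed. Let $Z$ be the
intersection of these sets over all $I$. By Step 3, each fibre of
$Z \to X$ has codimension greater than $\dim X$ in $\mathcal{V}$. Hence
$Z$ does not dominate $\mathcal{V}$.

Take a tuple outside the image of $Z$. By Nakayama's lemma, for each
$y \in X$ the localization of $Acm$ at $y$ contains that of some $M_I$
with $0 \in I$. In particular it contains every $e_\kappa$. Therefore
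$e_\kappa \in Acm$ for all $\kappa$, and $M = Acm$.
\end{proof}

\section{Stable rank, free summands and cancellation}\label{Sstable}

It remains to deduce Theorem \ref{Tsimple}. The passage from a generation
statement to splitting and cancellation follows the pattern of \cite{St2}.
We include the details, which become short once part (1) is available.

\begin{proof}[Proof of Theorem \ref{Tsimple}]
Both classes of rings are noetherian and closed under passing to the
opposite ring. (For a GWA, use the anti-involution that fixes $D$ and
exchanges $u$ and $d$.) So whatever we prove for left modules also holds
for right modules.\medskip

(1) Case (ii) is Theorem \ref{Tgwa}. In case (i), the only prime ideal is
$0$, and $\rho_0(M) = 0$. Moreover, $M$ has no finite-dimensional simple
quotients: either $A$ has no nonzero finite-dimensional modules, or $A$ is
artinian and $M = 0$. Now apply Theorem \ref{Tgen} with $r = 1$. For the
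last assertion, take $M = A/Ac$.\medskip

(2) The module $Q(A) \otimes_A M$ is generated over $Q(A)$ by
$\lceil \rho_0(M) \rceil$ elements, which may be taken in $M$. The
quotient of $M$ by the submodule that they generate is torsion, hence
cyclic by (1). A one-sided ideal has rank at most one.\medskip

(3) Suppose $A a_1 + A a_2 + A a_3 = A$. We must find $x_1, x_2 \in A$
with
\[
A(a_1 + x_1 a_3) + A(a_2 + x_2 a_3) = A.
\]
We may assume $a_3 \neq 0$. After a suitable choice of $x_1$, we may also
assume $a_1 \neq 0$. Work in the torsion module $A/Aa_1$, and choose
$c \neq 0$ that kills the class of $a_2$. Apply (1) to the submodule
generated by $a_3$. This gives $x_2$ such that $c x_2 a_3$ generates that
submodule. Since $c(a_2 + x_2 a_3) \equiv c x_2 a_3$, the submodule
generated by $a_2 + x_2 a_3$ contains $a_3$, hence also $a_2$. This proves
that the stable rank is at most two.

Now let $M$ have rank at least two. Call an element of a module
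\emph{unimodular} if some homomorphism to $A$ sends it to $1$. We claim
that if $(m,b) \in M \oplus A$ is unimodular, then $m + bn$ is unimodular
in $M$ for some $n \in M$.

We may assume $b \neq 0$. After adding an element of $bM$ to $m$, we may
also assume that $m$ is not torsion. Write $\varphi(m) + b b' = 1$, with
$\varphi \in \Hom_A(M,A)$ and $b' \in A$. Finitely generated torsion-free
modules embed in free modules, and $M$ has rank at least two. So there are
$\psi_1, \psi_2 \in \Hom_A(M,A)$ and $n_0 \in M$ with
\[
\psi_1(m) \neq 0, \qquad \psi_1(n_0) = 0, \qquad \psi_2(n_0) \neq 0.
\]
Choose $c \neq 0$ with $\psi_2(m) c \in \psi_1(m) A$. By (1) for right
modules, there is $x \in A$ such that $b x \psi_2(n_0) c$ generates the
image of $bA$ in the torsion module $A/\psi_1(m)A$.

Put $m' := m + b x n_0$, and consider the right ideal
$J := \{ \psi(m') : \psi \in \Hom_A(M,A) \}$. It contains
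$\psi_1(m') = \psi_1(m)$. It also contains $\psi_2(m')c$, which is
congruent to $b x \psi_2(n_0) c$ modulo $\psi_1(m)A$. So $J \supset bA$.
Finally, $J$ contains $\varphi(m') \in \varphi(m) + bA$. Thus $J = A$,
which proves the claim.

Applied to $(0,1)$, the claim shows that $M$ contains a unimodular
element, and so has a free summand. For cancellation, it suffices to show
that every unimodular $(m,b) \in M \oplus A$ is carried to $(0,1)$ by an
automorphism of $M \oplus A$. This is achieved by three elementary
automorphisms:
\[
(m,b) \longmapsto (m + bn,\ b) \longmapsto (m + bn,\ 1)
\longmapsto (0,1),
\]
where the second step uses that $m + bn$ is unimodular.
\end{proof}

Corollary \ref{Cexamples} follows at once, since each algebra listed there
is simple and almost commutative.

Both of our proofs use points: those of $\Spec \gr A$ in Theorem
\ref{Tgen}, and those of $\Spec D$ in Theorem \ref{Tgwa}. The second proof
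also uses the fact that an interval has only two endpoints, which has no
analogue in higher rank. This leaves the following problems.\medskip

\noindent \textbf{Question.}
Does Theorem \ref{Tsimple} hold for simple GWAs of arbitrary rank over
affine domains, and in particular for all simple quantum tori? In Theorem
\ref{Tgen}, can one allow infinitely many finite-dimensional simple
quotients when $A$ is the enveloping algebra of a semisimple Lie algebra?

\begin{thebibliography}{BGT}

\bibitem[Ba1]{Ba1}
V.~V. Bavula,
\emph{Generalized Weyl algebras and their representations},
Algebra i Analiz \textbf{4} (1992), 75--97.

\bibitem[Ba2]{Ba2}
V.~V. Bavula,
\emph{Module structure of the tensor product of simple algebras of Krull
dimension one},
An. \c{S}tiin\c{t}. Univ. Ovidius Constan\c{t}a Ser. Mat. \textbf{4}
(1996), 7--21.

\bibitem[Ba3]{Ba3}
V.~V. Bavula,
\emph{Filter dimension of algebras and modules, a simplicity criterion of
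generalized Weyl algebras},
Comm. Algebra \textbf{24} (1996), 1971--1992.

\bibitem[BGT]{BGT}
J.~P. Bell, D.~Ghioca, and T.~J. Tucker,
\emph{The dynamical Mordell--Lang problem for Noetherian spaces},
Funct. Approx. Comment. Math. \textbf{53} (2015), 313--328.

\bibitem[Be]{Be}
G.~Bellamy,
\emph{Module structure of Weyl algebras},
survey, arXiv preprint, 2025.

\bibitem[BL]{BL}
J.~Bernstein and V.~Lunts,
\emph{On non-holonomic irreducible $D$-modules},
Invent. Math. \textbf{94} (1988), 223--243.

\bibitem[CH]{CH}
S.~C. Coutinho and M.~P. Holland,
\emph{Module structure of rings of differential operators},
Proc. London Math. Soc. (3) \textbf{57} (1988), 417--432.

\bibitem[ER]{ER}
D.~Eisenbud and J.~C. Robson,
\emph{Modules over Dedekind prime rings},
J. Algebra \textbf{16} (1970), 67--85.

\bibitem[Ga]{Ga}
J.~Gaddis,
\emph{The Weyl algebra and its friends: a survey},
arXiv:2305.01609.

\bibitem[GW]{GW}
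K.~R. Goodearl and R.~B. Warfield, Jr.,
\emph{An introduction to noncommutative Noetherian rings},
second edition, Cambridge University Press, 2004.

\bibitem[Gr]{Gr}
M.~Gromov,
\emph{Partial differential relations},
Springer, 1986.

\bibitem[Jo]{Jo}
D.~A. Jordan,
\emph{Primitivity in skew Laurent polynomial rings and related rings},
Math. Z. \textbf{213} (1993), 353--371.

\bibitem[KT]{KT}
A.~Khare and A.~Tikaradze,
\emph{On Category $\mathcal{O}$ over triangular Generalized Weyl
Algebras},
J. Algebra \textbf{449} (2016), 687--729; arXiv:1507.05894.

\bibitem[LO]{LO}
H.~Li and F.~Van Oystaeyen,
\emph{Zariskian filtrations},
Kluwer, 1996.

\bibitem[MR]{MR}
J.~C. McConnell and J.~C. Robson,
\emph{Noncommutative Noetherian rings},
Graduate Studies in Mathematics \textbf{30}, American Mathematical
Society, 2001.

\bibitem[Sm]{Sm}
S.~P. Smith,
\emph{A class of algebras similar to the enveloping algebra of
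$\mathfrak{sl}(2)$},
Trans. Amer. Math. Soc. \textbf{322} (1990), 285--314.

\bibitem[St1]{St1}
J.~T. Stafford,
\emph{Completely faithful modules and ideals of simple Noetherian rings},
Bull. London Math. Soc. \textbf{8} (1976), 168--173.

\bibitem[St2]{St2}
J.~T. Stafford,
\emph{Module structure of Weyl algebras},
J. London Math. Soc. (2) \textbf{18} (1978), 429--442.

\bibitem[St3]{St3}
J.~T. Stafford,
\emph{Generating modules efficiently: algebraic $K$-theory for
noncommutative Noetherian rings},
J. Algebra \textbf{69} (1981), 312--346.

\bibitem[To]{To}
J.-C. Tougeron,
\emph{Id\'eaux de fonctions diff\'erentiables},
Springer, 1972.

\end{thebibliography}

\end{document}
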